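\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,lmodern}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CS}{\mathrm{CS}}
\newcommand{\TCS}{\mathrm{Tree\text{-}CS}}
\newcommand{\NCS}{\mathrm{N\text{-}CS}}
\newcommand{\Black}{\mathsf{Black}}
\newcommand{\Blue}{\mathsf{Blue}}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\Peb}{\mathsf{Peb}}
\newcommand{\M}{\mathbb{M}}

\title{Blue versus black pebbling of refutations:\\
the gap between tree-like and general Resolution space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jaser and Tor\'an proved that the tree-like Resolution space of a formula is the least blue pebbling cost of its refutation graphs. The general clause space is the least black pebbling cost of the same graphs. The largest known gap between these two minima was a logarithmic factor, and they left open whether it can be larger.

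We show that the gap can be superpolynomial, and we determine it for small space. For $s$ between a constant and $\sqrt{\log n}$, the largest tree-like space of a formula with $n$ variables and clause space at most $s$ is
$$\Bigl(2+\frac{\log n}{s^2}\Bigr)^{\Theta(s)}.$$
The lower bound holds for 7-CNF formulas with at most $n$ clauses whose small space refutations are even negative. Thus negative space $O(\sqrt{\log n})$ is compatible with tree-like space $2^{\Omega(\sqrt{\log n})}$, and constant negative space with any fixed power of $\log n$.

It follows that clause space is not polynomially related to the logarithm of tree-like size, which answers a question of Papamakarios and Razborov. It also follows that some formulas refutable in clause space 10 have no refutation of constant space and polynomial length. In contrast, we prove that variable space and depth are polynomially related up to logarithmic factors, which answers a question of Razborov.
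\end{abstract}

\section{Introduction}

The clause space $\CS(F)$ of an unsatisfiable formula $F$ counts the clauses that must be in memory at the same time in order to refute $F$ in Resolution. Restricting the refutations to tree-like or to negative ones gives the measures $\TCS(F)$ and $\NCS(F)$. The tree-like measure is especially well understood. It has an exact description by a two-player game, and up to a factor $\log n$ it is the logarithm of the size of the smallest DPLL search tree for $F$.

Both $\CS$ and $\TCS$ are pebbling costs. Esteban and Tor\'an \cite{ET01} described the first one by the black pebble game. Jaser and Tor\'an \cite{JT26} recently introduced the blue cost of the red--blue game, and their main theorem describes the second one:
\begin{equation}\label{eq:char}
\CS(F)=\min_{\pi}\Black(G_\pi),\qquad \TCS(F)=\min_{\pi}\Blue(G_\pi).
\end{equation}
Both minima range over the graphs $G_\pi$ of all Resolution refutations $\pi$ of $F$. These identities are exact, but they do not say how far apart the two minima can be. That is the question studied here.

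The difficulty lies in the length of the refutations. Binary search through a refutation of space $s$ and length $L$ gives $\TCS(F)=O(s\log L)$. To beat a logarithmic gap one therefore needs formulas that have small space refutations, but only extremely long ones. To bound the gap from above one needs an argument that does not depend on $L$, which may be exponential in the number of variables even for constant $s$. We provide both.

\subsection{Related results}

Formulas with $n$ variables, clause space $O(s)$ and tree-like space $\Omega(s\log n)$ appear in \cite{JMNZ12,TW21}. They are lifted pebbling formulas, and in \cite{TW21} the separation comes from the gap between black and reversible pebbling found in \cite{CLNV15}. Jaser and Tor\'an obtain the same factor between negative and tree-like space, with $\NCS=O(1)$ and $\TCS=\Theta(\log n)$. They record as open whether the logarithmic factor between general and tree-like space can be improved \cite[Section~7]{JT26}. We know of no earlier upper bound on $\TCS$ in terms of $\CS$ and $n$ alone, other than the general bound $n+2$.

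Papamakarios and Razborov \cite{PR23} proved that several measures are equivalent up to polynomials and factors of $\log n$. They include tree-like space, regular space, the logarithm of tree-like size, and the least product of space and the logarithm of length. They left open whether clause space itself belongs to this group. A related question is whether constant space can always be achieved together with polynomial length; see the survey \cite{Nor13}. Ben-Sasson and Nordstr\"om \cite{BN11} showed that constant space can force quadratic length. The superpolynomial trade-offs in \cite{BN11,BBI16} concern formulas whose space is not constant.

Razborov \cite{Raz18} studied the analogous problem for variable space. He proved that this measure is equivalent to depth when excessively long refutations are penalized, and left open whether the penalty is needed.

\subsection{Our results}

\begin{theorem}[Main theorem]\label{thm:main}
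There is a constant $s_0$ such that the following holds for all integers $n,s$ with $s_0\le s\le\sqrt{\log n}$. Among the unsatisfiable CNF formulas $F$ with at most $n$ variables and $\CS(F)\le s$, the largest value of $\TCS(F)=\min_\pi\Blue(G_\pi)$ is
$$\Bigl(2+\frac{\log n}{s^2}\Bigr)^{\Theta(s)}.$$
The lower bound is attained by 7-CNF formulas with at most $n$ clauses and $\NCS(F)\le s$.
\end{theorem}

The constants in the exponent are absolute. The theorem follows from two bounds that hold for all values of their parameters.

\begin{theorem}\label{thm:lower}
Let $h,r\ge1$ and $K=\binom{h+r}{r}$. There is an explicit unsatisfiable 7-CNF formula $F_{h,r}$ with $K^{O(h+r)}$ variables and clauses such that
$$\NCS(F_{h,r})\le 2r+6\qquad\text{and}\qquad \TCS(F_{h,r})\ge K+1 .$$
\end{theorem}

\begin{theorem}\label{thm:upper}
Let $F$ be an unsatisfiable CNF formula with at most $n\ge2$ variables and $\CS(F)\le s$. For every integer $h\ge 1$,
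$$\TCS(F)=O\Bigl(\tbinom{h+s}{s}^{2}\, n^{1/h}\, s^2\log n\Bigr).$$
\end{theorem}

The formulas $F_{h,r}$ are defined in Section~\ref{sec:formulas} and analyzed in Sections~\ref{sec:neg} and~\ref{sec:tree}. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. That section starts with a simpler form of the argument, which shows that variable space $w$ implies depth $O(w^3\log^2 n)$.

In Section~\ref{sec:comparing} we derive the main theorem and the length--space trade-offs. We also obtain a lower bound on the general clause space of the pebbling formulas $\Peb_G[\vee]$ that applies to arbitrary graphs. The existence of such a bound is listed as open in \cite{JT26}. Table~\ref{tab} summarizes the bounds on the gap.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Clause space} & \textbf{Earlier lower bound} & \textbf{New lower bound} & \textbf{New upper bound}\\
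\hline
$s=2r+6$, $r$ fixed & $\Omega(\log n)$ & $\Omega\bigl((\frac{\log n}{\log\log n})^{r}\bigr)$ & $O\bigl((\log n)^{2s+1}\bigr)$\\
\hline
$s_0\le s\le\sqrt{\log n}$ & $\Omega(s\log n)$ & $(2+\frac{\log n}{s^2})^{\Omega(s)}$ & $(2+\frac{\log n}{s^2})^{O(s)}$\\
\hline
$\sqrt{\log n}\le s\le(\log n)^{O(1)}$ & $\Omega(s\log n)$ & $2^{\Omega(\sqrt{\log n})}$ & $2^{O(\sqrt{\log n\,\log s})}$\\
\hline
\end{tabular}
\caption{The largest tree-like space of a formula with $n$ variables and clause space at most $s$. The new lower bounds also hold with negative space in place of clause space.}\label{tab}
\end{table}

Several ingredients have precedents. In our formulas each level uses all the alternatives on the next one, as in the graphs of Carlson and Savage \cite{CS82}. Moving a state between a few tracks recalls bounded width branching programs \cite{Bar89}. Replacing a variable by a conjunction of two is dual to the $\vee$ substitution used in \cite{BIW04,JT26}. The upper bound uses the fact that $s$ literals suffice to satisfy a satisfiable set of $s$ clauses, as in \cite{AD08}. It narrows an interval of configurations, as in \cite{Raz18,GKT19}, and it queries frequent literals, as in \cite{CEI96,BW01}. The recursion behind the binomial coefficient is familiar from quasi-polynomial algorithms for parity games \cite{Par19}.

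\section{Preliminaries}

Logarithms are in base 2 and $[k]=\{1,\dots,k\}$.

\subsection{Resolution and space}

A \emph{configurational refutation} of $F$ of \emph{length} $L$ is a sequence $\M_0,\dots,\M_L$ of sets of clauses, where $\M_0$ is empty and $\M_L$ contains the empty clause. Each step downloads a clause of $F$ (an axiom), erases a clause, or adds the resolvent of two clauses in memory. Its \emph{clause space} is $\max_t|\M_t|$. Its \emph{variable space} is the largest number of distinct variables in one $\M_t$.

A refutation is \emph{tree-like} if each derived clause is used at most once, and \emph{negative} if every inference has a premise without positive literals. The least clause space of general, tree-like and negative refutations is denoted by $\CS(F)$, $\TCS(F)$ and $\NCS(F)$. The \emph{depth} of $F$ is the least height of a refutation graph. Equivalently, it is the least depth of a decision tree that finds a falsified axiom.

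\subsection{Games}

In the black pebble game on a DAG, a vertex may be pebbled when all its predecessors carry pebbles, and pebbles may be removed freely. $\Black(G)$ is the number of pebbles needed to reach the sink. In the red--blue game the sink starts red, and one player repeatedly picks a vertex that the other colors red or blue. Play stops when all the predecessors of some red vertex are blue. $\Blue(G)$ is one plus the number of blue answers under optimal play \cite{JT26}. These games enter only through~(\ref{eq:char}). Our proofs use the following game from \cite{PI00}.

\begin{definition}[Prover--Delayer game]
Two players build a partial assignment $\rho$, until it falsifies an axiom of $F$. In each round Prover names an unassigned variable. Delayer either gives it a value, or answers $*$. In the second case she scores a point and Prover gives the value. $\PD(F)$ is the number of points that Delayer can guarantee.
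\end{definition}

\begin{theorem}[\cite{ET03}, with the conventions of \cite{JT26}]\label{thm:pd}
For every unsatisfiable CNF formula $F$, $\TCS(F)=\PD(F)+2$.
\end{theorem}

Fix a configurational refutation and a partial assignment $\rho$. A time $t$ is \emph{true} if $\rho$ satisfies every clause in $\M_t$, and \emph{false} if $\rho$ falsifies some clause in $\M_t$. A \emph{window} is a pair $a<b$ with $a$ true and $b$ false. We write $(a,b)$ both for the window and for the set of times strictly between its ends. The pair $(0,L)$ is always a window. The next lemma is standard; see \cite{TW21,PR23}.

\begin{lemma}\label{lem:search}
If $(a,a+1)$ is a window, then $\rho$ falsifies an axiom. If $F$ has a refutation of clause space $s$ and length $L$, then $\PD(F)\le s\lceil\log L\rceil$.
\end{lemma}

\begin{proof}
The step from $a$ to $a+1$ adds a falsified clause. This cannot be the resolvent of two satisfied clauses, so it is an axiom. Prover can decide a clause for at most one point, by querying its variables and satisfying the clause at the first $*$. So he can make any time true or false for at most $s$ points, and binary search gives the bound.
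\end{proof}

\section{The formulas}\label{sec:formulas}

Fix $h,r\ge1$ and put $K=\binom{h+r}{r}$, $D=K-1$ and $m=r+1$. Note that $2\le m\le K$.

The formula describes a recursive program with $D$ nested levels of calls. The whole call stack travels on one of $m$ \emph{tracks}, and it can change track at every call and every return. A general refutation follows the run of the program with one wide clause per track. In the game, Delayer will block single tracks and earn a point on every level. The levels are arranged so that at most $r$ blocked tracks have to be passed in series.

\subsection{Levels}

Consider the tree whose nodes are the non-increasing sequences over $[r]$ of length at most $h$. The parent of a sequence is obtained by deleting its last entry. There are $K$ nodes. Number them $0,\dots,D$ in lexicographic order, with a sequence preceding its extensions, and call these numbers \emph{levels}. This is a preorder of the tree, with root $0$. The \emph{type} $p(g)\in[r]$ of a level $g\ge1$ is its last entry.

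Let $A(j)$ be the set of ancestors of $j$, including $j$ and excluding the root. Then $|A(j)|\le h$. Let
$$P(j)=\{g>j : \text{the parent of $g$ is at most } j\}.$$

\begin{lemma}\label{lem:levels}
Let $0\le j<D$ and let $g_0<g_1<\cdots$ be the elements of $P(j)$.
\begin{enumerate}
\item $g_0=j+1$, and the subtrees rooted at $g_0,g_1,\dots$ are consecutive intervals that partition $\{j+1,\dots,D\}$.
\item $p(g_0)<p(g_1)<\cdots$. In particular $|P(j)|\le r$.
\item $A(g_k)\setminus\{g_k\}\subseteq A(g_0)\setminus\{g_0\}\subseteq A(j)$ for all $k$.
\item If $j'$ is in the subtree of $g_0$, then $g_k\in P(j')$ for all $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j$ be the sequence $(p_1,\dots,p_d)$ and put $p_0=r$. In increasing order, $P(j)$ starts with the children $(p_1,\dots,p_d,p)$, $1\le p\le p_d$, which exist only if $d<h$. They are followed, for $i=d,d-1,\dots,1$, by the nodes $(p_1,\dots,p_{i-1},p)$ with $p_i<p\le p_{i-1}$. The first three items can be read off this list. For the last one, the parent of $g_k$ is at most $j$, and $j<j'<g_k$.
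\end{proof}

\subsection{Variables}

A \emph{stack} of length $\ell\in\{0,\dots,D\}$ is a sequence $\sigma=(\sigma_1,\dots,\sigma_\ell)\in[K]^\ell$. We call $\sigma_g$ its \emph{digit} at level $g$. The empty stack is $\lambda$, and $\sigma c$ is $\sigma$ extended by the digit $c$. For a set $I$ of levels, $\sigma|_I$ is the restriction of $\sigma$ to $I\cap[\ell]$. The \emph{procedure} of $\sigma$ is
$$v(\sigma)=(\ell,\ \sigma|_{A(\ell)}),$$
and its level is $\ell$. Informally, for $\ell<D$ it calls $v(\sigma1),\dots,v(\sigma K)$ in this order. Procedures of level $D$ are \emph{leaves}. Many stacks have the same procedure.

\begin{definition}[Records]
A stack $\sigma$ of length $\ell$ gives records of two distinct kinds.
\begin{itemize}
\item For $0\le c\le K$, the \emph{active record} $Q(\sigma,c)=(\ell,\ \sigma|_{A(\ell)},\ c)$. It has level $\ell$ and \emph{counter} $c$. For $\ell=D$ only the counters $0$ and $K$ are used.
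\item For $0\le j<\ell$, the \emph{waiting record} $W(\sigma,j)=(j,\ \sigma|_{A(j)\cup P(j)})$. It has level $j$ and counter $\sigma_{j+1}-1$.
\end{itemize}
Two records of the same kind are equal if the displayed tuples are equal. A record of level $j$ contains the digits on $A(j)$, so it determines a procedure of level $j$, called its \emph{owner}.
\end{definition}

The counter is the number of calls that the owner has completed. For every record $X$ and track $i\in[m]$ there is a \emph{cell} $X^i$, consisting of two variables $X^i_1,X^i_2$. A \emph{setting} of a cell is any assignment to these variables, and its \emph{value} is their conjunction.

A \emph{dial} has variables $d_1,\dots,d_m,e_1,\dots,e_{m-1}$ and the axioms
$$\bar e_{k-1}\vee d_k\vee e_k\qquad(k\in[m]),$$
where the literals $\bar e_0$ and $e_m$ are left out. \emph{Position} $k$ of the dial is the assignment in which $d_j=1$ exactly for $j=k$, and $e_j=1$ exactly for $j<k$. Every position satisfies the axioms, and every variable takes both values in suitable positions.

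A \emph{switch} consists of two dials. A \emph{setting} of a switch puts them in positions $k$ and $k'$, and its \emph{value} is the element of $[m]$ congruent to $k+k'$ modulo $m$. Every procedure $v$ of level at least 1 owns two switches $\alpha_v(i)$ and $\beta_v(i)$ for each track $i$.

Cells and switches are called \emph{gadgets}. They partition the variables, and they have the following evident property.

\begin{lemma}\label{lem:gadget}
Give an arbitrary value to one variable of a gadget. In a cell, this extends to a setting of value $0$. In a switch, it extends to a setting of any prescribed value.
\end{lemma}

\subsection{Axioms}

We write axioms as implications. The expression $X^i\wedge Y^i\wedge[\beta_v(i)=i']\to Z^{i'}$ stands for the clauses
$$\bar X^i_1\vee\bar X^i_2\vee\bar Y^i_1\vee\bar Y^i_2\vee\bar d_k\vee\bar d'_{k'}\vee Z^{i'}_b
\qquad(b\in\{1,2\},\ k+k'\equiv i' \bmod m),$$
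where $d$ and $d'$ belong to the two dials of $\beta_v(i)$. Implications with other premises are expanded in the same way. Tautologies are discarded.

For a stack $\sigma$ of length $\ell<D$ and a digit $c\in[K]$, define
\begin{equation}\label{eq:xyz}
\begin{array}{llll}
X_j=W(\sigma,j), & Y_j=W(\sigma c,j), & Z_j=W(\sigma,j) & \text{for } 0\le j<\ell,\\[2pt]
X_\ell=Q(\sigma,c-1), & Y_\ell=W(\sigma c,\ell), & Z_\ell=Q(\sigma,c). &
\end{array}
\end{equation}
These are the records of level $j$ before, during and after the call to $v(\sigma c)$.

\begin{definition}[The formula $F_{h,r}$]
The formula contains the axioms of all dials. For all $\sigma,c$ as above, with $v=v(\sigma c)$, all $0\le j\le\ell$ and all $i,i'\in[m]$, it contains
\begin{align*}
X_j^i\wedge[\alpha_v(i)=i']&\to Y_j^{i'}, &&\text{(call axioms)}\\
[\alpha_v(i)=i']&\to Q(\sigma c,0)^{i'}, &&\text{(start axioms)}\\
Y_j^i\wedge Q(\sigma c,K)^i\wedge[\beta_v(i)=i']&\to Z_j^{i'}. &&\text{(return axioms)}
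\end{align*}
For all stacks $\sigma$ of length $D$ and all $i$, it contains the \emph{leaf axioms} $Q(\sigma,0)^i\to Q(\sigma,K)^i$ of the leaf $v(\sigma)$. Finally, it contains the \emph{root axioms}: the unit clauses $Q(\lambda,0)^1_1$ and $Q(\lambda,0)^1_2$, and for each $i$ the two-literal clause stating that $Q(\lambda,K)^i$ has value $0$.
\end{definition}

A record contains at most $h+r$ digits, so there are $K^{O(h+r)}$ variables. The formula is a set of clauses of width at most 7. Hence it also has only $K^{O(h+r)}$ clauses, although the number of stacks is far larger.

\section{The space of $F_{h,r}$ in negative Resolution}\label{sec:neg}

\begin{theorem}\label{thm:neg}
$F_{h,r}$ is unsatisfiable and $\NCS(F_{h,r})\le 2r+6$.
\end{theorem}

We first show how to branch over a dial. A derivation \emph{uses $w$ slots} if it never holds more than $w$ clauses in addition to those stored when it begins.

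\begin{lemma}\label{lem:dial}
Let $C$ be a clause with only negative literals and no variable of a given dial. Suppose that each $C\vee\bar d_k$, $k\in[m]$, has a negative derivation using $w\ge3$ slots. Then $C$ has a negative derivation using $w+1$ slots.
\end{lemma}

\begin{proof}
We go through $k=m,\dots,1$. At the start of step $k<m$ we hold $C\vee\bar e_k$. Derive $C\vee\bar d_k$ and resolve it with the $k$-th dial axiom. If $k<m$, resolve the result with $C\vee\bar e_k$. This gives $C\vee\bar e_{k-1}$, which is $C$ for $k=1$. Each inference has a negative premise. Erasing clauses after use, we need $\max\{w+1,4\}$ slots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
A \emph{state} is a pair $(\sigma,c)$ with $0\le c\le K$, where $c\in\{0,K\}$ if $\sigma$ has length $D$. The depth-first traversal of the tree of stacks leads from $(\lambda,0)$ to $(\lambda,K)$ by steps of three kinds:
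\begin{itemize}
\item a call, from $(\sigma,c-1)$ to $(\sigma c,0)$;
\item a return, from $(\sigma c,K)$ to $(\sigma,c)$;
\item a leaf step, from $(\sigma,0)$ to $(\sigma,K)$, for $\sigma$ of length $D$.
\end{itemize}
For a state $u=(\sigma,c)$ and a track $i$, let $C_u^i$ consist of the negations of all the variables in the cells $Q(\sigma,c)^i$ and $W(\sigma,j)^i$, $0\le j<|\sigma|$. We derive the clauses $C^1_u,\dots,C^m_u$ for all states, going backwards through the traversal. For the last state they are root axioms. For the first state, $C_u^1$ and the two unit root axioms give the empty clause.

Let $u'$ follow $u$, assume that $C_{u'}^1,\dots,C_{u'}^m$ are stored, and fix $i$. In a leaf step, $C_u^i$ is obtained by resolving $C_{u'}^i$ with two leaf axioms.

Otherwise consider the switch $\alpha_v(i)$ for a call, or $\beta_v(i)$ for a return, where $v=v(\sigma c)$. Fix positions $k,k'$ of its dials and let $i'\equiv k+k'$. Every literal of $C_{u'}^{i'}$ that is not in $C_u^i$ is the negation of the only positive literal of a call, start or return axiom whose other literals lie in
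$$C_u^i\vee\bar d_k\vee\bar d'_{k'}.$$
Resolving $C_{u'}^{i'}$ with these axioms one after another derives the displayed clause. All the resolvents are negative, and three slots suffice. Two applications of Lemma~\ref{lem:dial} then give $C_u^i$ using five slots.

During this derivation we store the $m$ clauses for $u'$ and at most $m-1$ finished clauses for $u$. When all $m$ are finished, we erase those for $u'$. The space is at most $2m+4=2r+6$.
\end{proof}

\section{The tree-like space of $F_{h,r}$}\label{sec:tree}

\begin{theorem}\label{thm:tree}
$\PD(F_{h,r})\ge D$.
\end{theorem}

Together with Theorems~\ref{thm:pd} and~\ref{thm:neg}, this proves Theorem~\ref{thm:lower}. We first describe a family of assignments, each of which falsifies only the axioms of one leaf. Then we show that Delayer can stay within this family while fixing one digit per point.

\subsection{Plans}

\begin{definition}[Plans]
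A \emph{partial plan of depth $\ell$} colors some of the pairs $(g,c)\in[D]\times[K]$ red or blue. The others are \emph{free}. On each level $g\le\ell$ exactly one pair $(g,c^*_g)$ is red and all the others are blue. On the levels $g>\ell$ no pair is red.

Each blue pair comes with a set $S_{g,c}\subseteq[p(g)+1]$ of size $p(g)$. The increasing bijection from $[p(g)]$ to $S_{g,c}$ is denoted by $\delta_{g,c}$.

A \emph{plan} is a partial plan of depth $D$. It is a \emph{completion} of a partial plan if it keeps the colors and sets of the latter.
\end{definition}

Fix a plan and put $c^*_{D+1}=1$. A procedure of level $j$ is \emph{red} if its digit at every $g\in A(j)$ is $c^*_g$. Otherwise it is \emph{blue}, and its \emph{top} is the pair $(g,c)$, where $g$ is the least level in $A(j)$ at which its digit $c$ differs from $c^*_g$. The plan gives a value to every gadget, as follows.

\paragraph{Switches.}
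We view $\alpha_v$ and $\beta_v$ as maps from $[m]$ to $[m]$. If $v$ is red, both are constantly 1. Let $v$ be blue, with level $j$ and top $(g,c)$, and write $S=S_{g,c}$.
\begin{itemize}
\item If $j=g$, then $\alpha_v=\delta_{g,c}$ on $[p(g)]$ and $\beta_v=\delta_{g,c}^{-1}$ on $S$.
\item If $j>g$, then $\alpha_v$ and $\beta_v$ are the identity on $S$.
\end{itemize}
All the remaining values are $\min S$. In both cases $\alpha_v([m])\subseteq S$.

\paragraph{Cells.}
For each record $X$ we define a set $T(X)\subseteq[m]$. The cell $X^i$ has value 1 exactly when $i\in T(X)$.

If the owner of $X$ is red and has level $j$, then $T(X)=[m]$ when the counter of $X$ is less than $c^*_{j+1}$, and $T(X)=\emptyset$ otherwise.

Suppose the owner is blue with top $(g,c)$. The \emph{chain} of $X$ is the list $(g_0,c_0),\dots,(g_t,c_t)$, where $g_0<\dots<g_t$ are the levels in $P(g-1)$ at which $X$ contains a digit, and $c_k$ is that digit. By Lemma~\ref{lem:levels}(1,4), we have $(g_0,c_0)=(g,c)$, and if $X$ is $W(\sigma,j)$ or $Q(\sigma,\cdot)$, then
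\begin{equation}\label{eq:chain}
\{g_0,\dots,g_t\}=P(g-1)\cap[\,|\sigma|\,].
\end{equation}
In particular $t=0$ for active records. If the chain contains a red pair, then $T(X)=[m]$. Otherwise
\begin{equation}\label{eq:T}
T(X)=\delta_{g_t,c_t}\circ\dots\circ\delta_{g_0,c_0}\bigl([p(g_0)]\bigr).
\end{equation}
This composition is defined, because $S_{g_k,c_k}\subseteq[p(g_k)+1]\subseteq[p(g_{k+1})]$ by Lemma~\ref{lem:levels}(2).

\begin{lemma}\label{lem:plan}
Fix a plan, and give every gadget a setting with the value prescribed by the plan. Then every falsified axiom is a leaf axiom of the unique red leaf.
\end{lemma}

\begin{proof}
The dial axioms hold in all settings. Consider the active records of a procedure $v(\tau)$. If it is red, then
$$T(Q(\tau,0))=[m]\quad\text{and}\quad T(Q(\tau,K))=\emptyset .$$
If it is blue with top $(g,c)$, then both sets are $S_{g,c}$. This verifies the start axioms and the leaf axioms of blue leaves. It also verifies the root axioms, since $v(\lambda)$ is red.

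Now fix $\sigma$ of length $\ell<D$, a digit $c$ and a level $j\le\ell$. Use the notation~(\ref{eq:xyz}), and put $v=v(\sigma c)$ and $E=Q(\sigma c,K)$. The call and return axioms hold provided that
$$\text{(a)}\ \ \alpha_v(T(X_j))\subseteq T(Y_j),\qquad\qquad
\text{(b)}\ \ \beta_v\bigl(T(Y_j)\cap T(E)\bigr)\subseteq T(Z_j).$$
The records $X_j,Y_j,Z_j$ have the same owner.

\emph{The owner is red.} Then $X_j$ and $Y_j$ have the same counter, so $T(X_j)=T(Y_j)\in\{\emptyset,[m]\}$. This gives (a), and it gives (b) for $j<\ell$, where $Z_j=X_j$. For $j=\ell$, condition (b) can fail only if $T(Y_\ell)=[m]$ and $T(Z_\ell)=\emptyset$, that is, if $c=c^*_{\ell+1}$. But then $v$ is red by Lemma~\ref{lem:levels}(3), so $T(E)=\emptyset$ and (b) holds.

\emph{The owner is blue, with its top on level $g$.} By~(\ref{eq:chain}), $X_j$ and $Z_j$ have the same chain $(g_0,c_0),\dots,(g_t,c_t)$, and hence the same set $T$. The chain of $Y_j$ is this chain, extended by $(\ell+1,c)$ if $\ell+1\in P(g-1)$. If the chain of $X_j$ contains a red pair, all three sets are $[m]$ and we are done. Otherwise $T\subseteq S_{g_t,c_t}$.

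For every $g'\in P(g-1)$, the stack $\sigma$ has the red digits on $A(g')\setminus\{g'\}$. Indeed, this set is contained in $A(g)\setminus\{g\}$ by Lemma~\ref{lem:levels}(3), and $g$ is the level of the top. This identifies the color and the top of $v$ in each of the following cases.
\begin{enumerate}
\item $\ell+1\notin P(g-1)$. By Lemma~\ref{lem:levels}(1), $\ell+1$ is a proper descendant of $g_t$. So $v$ is blue with top $(g_t,c_t)$, and $\alpha_v,\beta_v$ are the identity on $T$. Since $T(Y_j)=T$, both conditions hold.
\item $\ell+1\in P(g-1)$ and $c=c^*_{\ell+1}$. Then $T(Y_j)=[m]$, which gives (a). Also $v$ is red, so $T(E)=\emptyset$, which gives (b).
\item $\ell+1\in P(g-1)$ and $c\ne c^*_{\ell+1}$. Then $v$ is blue with top $(\ell+1,c)$, and $T\subseteq[p(\ell+1)]$. Hence $T(Y_j)=\delta_{\ell+1,c}(T)=\alpha_v(T)$ and $\beta_v(T(Y_j))=T$. \qedhere
\end{enumerate}
\end{proof}

\subsection{The strategy of Delayer}

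A partial plan \emph{determines} a gadget if the gadget has the same value in all its completions.

\begin{lemma}\label{lem:refine}
Let $\Pi$ be a partial plan of depth $\ell<D$ with at least two free pairs on every level greater than $\ell$. Let $\Gamma$ be a gadget that $\Pi$ does not determine. Then $\Pi$ extends to a partial plan $\Pi'$ of depth $\ell+1$ such that
\begin{enumerate}
\item at most one new pair is colored on each level greater than $\ell+1$, and
\item $\Pi'$ determines $\Gamma$, with value $0$ if $\Gamma$ is a cell.
\end{enumerate}
\end{lemma}

\begin{proof}
By \emph{advancing} we mean coloring one free pair on level $\ell+1$ red, and the other free pairs on that level blue with arbitrary sets. Let $v$ be the owner of the switch $\Gamma$, or of the record of the cell $\Gamma$. Let $j$ be its level.

Suppose first that $j\le\ell$ and that $v$ has the red digits on $A(j)$. Then $v$ is red in all completions. As $\Gamma$ is not determined, it is a cell and $j=\ell$. Its value is 0 exactly when $c^*_{\ell+1}$ is at most the counter of its record, and this happens in some completion. We advance with the least free digit as $c^*_{\ell+1}$.

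Otherwise, let $g$ be the least level in $A(j)$ such that $(g,c)$ is not red in $\Pi$, where $c$ is the digit of $v$ at $g$. Once $(g,c)$ is blue, it is the top of $v$ in all completions. If $\Gamma$ is a switch, then $(g,c)$ must be free, since $\Gamma$ is not determined. We color it blue with any set, and advance.

It remains to treat a cell $\Gamma=X^i$. Let $(g_0,c_0),\dots,(g_t,c_t)$ be the chain that $X$ has when $(g,c)$ is the top of $v$. No pair of this chain is red in $\Pi$. Otherwise we would have $g\le\ell$, so $(g,c)$ would be blue and $\Gamma$ would have value 1 in all completions. The pairs are not all blue either, since then~(\ref{eq:T}) would determine $\Gamma$.

Let $(g_k,c_k)$ be the last free pair of the chain. Color the other free pairs of the chain blue, with arbitrary sets. The map
$$\psi=\delta_{g_t,c_t}\circ\dots\circ\delta_{g_{k+1},c_{k+1}},$$
which is the identity if $k=t$, is defined and injective on $[p(g_k)+1]$. So at most one element of this set is mapped to $i$. Color $(g_k,c_k)$ blue with a set $S_{g_k,c_k}$ that omits this element, if there is one. By~(\ref{eq:T}), in all completions $T(X)\subseteq\psi(S_{g_k,c_k})$, and therefore $i\notin T(X)$.

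The pairs of the chain lie on distinct levels. So a free pair is left on level $\ell+1$, and we can advance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
When Delayer has $\ell<D$ points, she holds a partial plan $\Pi$ of depth $\ell$ with at least $K-\ell\ge2$ free pairs on every level greater than $\ell$. Every gadget in which a variable has been queried is determined by $\Pi$. For each such gadget she has fixed a setting that has the determined value and agrees with the assignment built so far. At the start all pairs are free.

Suppose Prover queries a variable of a gadget $\Gamma$. If $\Pi$ determines $\Gamma$, she fixes a setting of the right value, unless she has one already, and answers according to it. If not, she answers $*$ and replaces $\Pi$ by the partial plan $\Pi'$ of Lemma~\ref{lem:refine}. By Lemma~\ref{lem:gadget}, some setting of $\Gamma$ agrees with Prover's choice and has the value determined by $\Pi'$. She fixes such a setting. The invariant is preserved.

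The game cannot end while $\ell<D$. For any completion of $\Pi$, the fixed settings extend to an assignment as in Lemma~\ref{lem:plan}. So an axiom falsified in the game would be a leaf axiom of the red leaf of every completion. But level $D$ has two free pairs. Hence there are completions with different red leaves, and different leaves share no axiom. Since the game does end, Delayer reaches $D$ points.
\end{proof}

\section{Upper bounds that do not depend on the length}\label{sec:upper}

Instead of halving the length of a window, Prover will reduce the amount of material that occurs in it. Although the window may be exponentially long, only few times can become its next left end. He prepares for all of them at once.

\subsection{Variable space}

The idea is easiest to see when whole configurations can be queried.

\begin{theorem}\label{thm:vspace}
If a formula with $n\ge2$ variables has a refutation of variable space $w$, then it has depth $O(w^3\log^2n)$.
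\end{theorem}

\begin{proof}
Let $B_t$ be the set of variables in $\M_t$. There are at most $N=(2n+1)^w$ assignments to sets of at most $w$ variables. Let $(a,b)$ be a window in which $\mu\ge1$ distinct sets $B_t$ occur. We show how to pass to a window with at most $\mu/2$ such sets, using $O(w\log N)$ queries.

For an assignment $y$, take the last $t\in(a,b)$ such that $y$ has domain $B_t$ and satisfies $\M_t$, if there is one. Call these times, together with $a$, \emph{candidates}. There are at most $N+1$ of them. The \emph{piece} of a candidate $x$ is the shortest interval $(x,e]$ with $e<b$ that contains more than $\mu/2$ distinct sets, if such an interval exists. In any collection of pieces, some set occurs in more than half of them. Choosing greedily, we find a family $\mathcal B$ of $O(\log N)$ sets such that every piece contains one of them.

Query all the variables of the sets in $\mathcal B$. Every time $t$ with $B_t\in\mathcal B$ is now true or false. Let $a'$ be the last true one in $(a,b)$, or $a$ if there is none. Then $a'$ is a candidate. Let $b'$ be the first time in $(a',b)$ with its set in $\mathcal B$, or $b$ if there is none. Then $b'$ is false. The window $(a',b')$ does not contain a piece of $a'$, so at most $\mu/2$ sets occur in it.

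After $O(\log N)$ rounds we have $b=a+1$, and Lemma~\ref{lem:search} applies.
\end{proof}

Variable space is at most depth \cite{Urq11}. So the two measures are polynomially related up to factors of $\log n$, which settles the question in \cite{Raz18}.

\subsection{Clause space}

Fix a refutation of clause space at most $s$, and put $\kappa=(2n+1)^{1/h}$. Throughout, $\rho$ is the current assignment in the Prover--Delayer game. If the game ends before Prover has carried out the strategy below, he only pays less.

For a set $U$ of times, let $\mu(U)$ be the number of distinct unassigned literals that occur in those clauses of the $\M_t$, $t\in U$, that $\rho$ does not satisfy. This number cannot increase when $\rho$ is extended or $U$ shrinks.

\begin{definition}[Selectors and moves]
For $0\le p\le s$, a \emph{$p$-selector} is a sequence $\Sigma=(\rho_p,\dots,\rho_s)$ of partial assignments. It \emph{selects} a time $t$ if, for each $q\in\{p,\dots,s\}$, at most $q$ clauses of $\M_t$ are not satisfied by $\rho_q$. It is \emph{short} if each $\rho_q$ assigns at most $s$ variables.

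A \emph{move} consists of an assignment $y$ to at most $s$ variables and a short selector $\Sigma$. It sends a pair of times $a<b$ to the following pair $a'<b'$. The time $a'$ is the last one in $[a,b)$ whose configuration is satisfied by $y$; if there is none, the result is undefined. The time $b'$ is the first one in $(a',b)$ selected by $\Sigma$, or $b$ if there is none.
\end{definition}

The effect of a move does not depend on $\rho$. The number of moves is at most
$$N=(s+1)(2n+1)^{s(s+2)}.$$
Put $J(p,k)=\binom{p+k}{k}$ and $\Delta=1+\kappa\,J(s,h)\ln N$.

\begin{lemma}\label{lem:reduce}
Let $0\le p\le s$ and $0\le k\le h$. Let $(a,b)$ be a window and let $\Sigma=(\rho_p,\dots,\rho_s)$ be a $p$-selector such that $\rho$ extends $\rho_p$. Let $U$ be the set of times in $(a,b)$ selected by $\Sigma$, and suppose that $\mu(U)<\kappa^k$.

Then Prover can reach a window $(a',b')\subseteq(a,b)$ disjoint from $U$, paying at most $(J(p,k)-1)\Delta$ points. Moreover, $(a',b')$ is obtained from $(a,b)$ by a sequence of $J(p,k)$ moves.
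\end{lemma}

\begin{proof}
We use induction on $p+k$.

If $p=0$ or $k=0$, every time in $U$ is already true or false, and no query is needed. Let $a'$ be the last true time in $[a,b)$. Let $b'$ be the first time of $U$ after $a'$, or $b$ if there is none. Then $b'$ is false, and $(a',b')$ is disjoint from $U$.

We check that this is a single move. Let $y\subseteq\rho$ consist of one satisfying literal for each clause of $\M_{a'}$. Then $a'$ is the last time in $[a,b)$ satisfied by $y$. If $b'<b$, shorten each $\rho_q$ by keeping one satisfying literal for each clause of $\M_{b'}$ that it satisfies. If $b'=b$, replace each $\rho_q$ by the empty assignment. The resulting short selector selects only times selected by $\Sigma$, and it selects $b'$ if $b'<b$. So this move produces $(a',b')$.

Now let $p,k\ge1$. Prover proceeds in three stages.

\emph{Stage 1.} Let $\mathcal A$ be the set of left ends of all the pairs obtainable from $(a,b)$ by $J(p-1,k)$ moves. This set does not depend on the course of the game, and $|\mathcal A|\le N^{J(s,h)}$.

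Call a time in $U$ \emph{light} if at most $p-1$ of its clauses are not satisfied by the current $\rho$. For $x\in\mathcal A$, let $e(x)$ be the first light time after $x$, or $b$ if there is none. Call $x$ \emph{open} if
$$\mu\bigl(U\cap(x,e(x))\bigr)\ge\kappa^{k-1},$$
and \emph{closed} otherwise. As $\rho$ grows, $e(x)$ cannot increase, so a closed $x$ stays closed. The \emph{piece} of an open $x$ is the shortest initial segment $U'$ of $U\cap(x,e(x))$ with $\mu(U')\ge\kappa^{k-1}$.

While open elements exist, Prover does the following, with the pieces recomputed each time. Since $\mu(U)<\kappa^k$, some unassigned literal is counted by $\mu$ in at least a $1/\kappa$ fraction of the pieces of the open elements. He queries its variable. If Delayer answers $*$, he makes the literal true.

In that case every $x$ whose piece counted the literal becomes closed. Indeed, some time in the piece gains a satisfied clause. It had at most $p$ unsatisfied clauses, so it becomes light. Then $U\cap(x,e(x))$ is a proper initial segment of the old piece, and its measure is less than $\kappa^{k-1}$.

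Thus each point closes at least a $1/\kappa$ fraction of the open elements. Each query assigns a variable, so the stage terminates. It costs at most $1+\kappa\ln|\mathcal A|\le\Delta$ points.

\emph{Stage 2.} Let $\rho_{p-1}$ be the assignment at the end of Stage 1. The selector $(\rho_{p-1},\rho_p,\dots,\rho_s)$ selects in $(a,b)$ exactly the times that are light at that moment. They form a subset of $U$, so the induction hypothesis for $(p-1,k)$ applies. It gives a window $(a_1,b_1)$ that contains none of these times and is obtained by $J(p-1,k)$ moves.

Hence $a_1\in\mathcal A$ and $b_1\le e(a_1)$, where $e(a_1)$ is taken at the end of Stage 1. Since $a_1$ was closed then,
$$\mu\bigl(U\cap(a_1,b_1)\bigr)<\kappa^{k-1}.$$

\emph{Stage 3.} Apply the induction hypothesis for $(p,k-1)$ to the window $(a_1,b_1)$ and the selector $\Sigma$. The resulting window is disjoint from $U$.

The number of moves is $J(p-1,k)+J(p,k-1)=J(p,k)$. The cost is at most
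$$\Delta+(J(p-1,k)-1)\Delta+(J(p,k-1)-1)\Delta=(J(p,k)-1)\Delta. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Apply Lemma~\ref{lem:reduce} to the window $(0,L)$, with $p=s$, $k=h$ and the selector consisting of the empty assignment. This selector selects all times, and $\mu(U)\le2n<\kappa^h$. The final window has $b'=a'+1$, so an axiom is falsified. Therefore
$$\PD(F)\le J(s,h)\,\Delta=O\bigl(J(s,h)^2\,n^{1/h}s^2\log n\bigr),$$
and Theorem~\ref{thm:pd} completes the proof.
\end{proof}

\section{Comparing the space measures}\label{sec:comparing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $R=(\log n)/s^2\ge1$.

For the upper bound take $h=\lceil sR\rceil\le 2sR$ in Theorem~\ref{thm:upper}. Then $n^{1/h}\le2^s$, $\binom{h+s}{s}\le(e(1+2R))^s$ and $s^2\log n=s^4R$. Each of these is at most $(2+R)^{O(s)}$.

For the lower bound let $k=\lceil\sqrt R\,\rceil\le2\sqrt R$. Take $r=\lfloor\varepsilon s\rfloor$ and $h=kr$, for a constant $0<\varepsilon\le1/4$ chosen below. Then
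$$(k+1)^r\le K\le(e(k+1))^r.$$
The logarithm of the number of variables and clauses of $F_{h,r}$ is
$$O\bigl((h+r)\log K\bigr)=O(k^2r^2)=O(\varepsilon^2\log n).$$
Choose $\varepsilon$ so that this is at most $\log n$, and let $s_0=\max\{12,2/\varepsilon\}$. For $s\ge s_0$ we have $r\ge\varepsilon s/2\ge1$ and $2r+6\le s$. By Theorem~\ref{thm:lower}, $\CS(F_{h,r})\le\NCS(F_{h,r})\le s$ and
$$\TCS(F_{h,r})\ge(1+\sqrt R)^r\ge(2+R)^{r/2}\ge(2+R)^{\varepsilon s/4}. \qedhere$$
\end{proof}

\begin{corollary}\label{cor:sep}
For all large $n$ there are 7-CNF formulas $F$ with at most $n$ variables and clauses such that
\begin{enumerate}
\item $\NCS(F)\le\sqrt{\log n}$ and $\TCS(F)=2^{\Omega(\sqrt{\log n})}$;
\item for any fixed $r\ge1$, $\NCS(F)\le2r+6$ and $\TCS(F)=\Omega\bigl((\log n/\log\log n)^r\bigr)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first item is Theorem~\ref{thm:main} with $s=\lfloor\sqrt{\log n}\rfloor$. For fixed $r$, the formula $F_{h,r}$ has size $2^{O(h\log h)}$ and $K=\Theta(h^r)$. So we can take $h=\Omega(\log n/\log\log n)$.
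\end{proof}

Tree-like refutations have size at least $2^{\PD(F)}$ \cite{PI00}. By the first item, the logarithm of tree-like size is therefore not bounded by any polynomial in $\CS(F)$ and $\log n$. So clause space does not belong to the group of measures in \cite{PR23}. The second item gives trade-offs for constant space.

\begin{corollary}\label{cor:tradeoff}
There are 7-CNF formulas with at most $n$ variables and clauses that are refutable in clause space $10$, and whose refutations in any fixed constant space have length $n^{\Omega(\log n/(\log\log n)^2)}$.

For every integer $c\ge1$ there are such formulas, refutable in constant space, for which every refutation in space $(\log n)^c$ has length at least $2^{(\log n)^c}$ when $n$ is large.
\end{corollary}

\begin{proof}
Combine Lemma~\ref{lem:search} and Theorem~\ref{thm:pd} with Corollary~\ref{cor:sep}(2), for $r=2$ and for $r=2c+1$.
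\end{proof}

Formulas of constant width and constant space have refutations of constant width \cite{AD08}, and hence of polynomial length. So for the formulas in Corollary~\ref{cor:tradeoff}, constant space and polynomial length are each achievable, but not together.

We finish with consequences of the upper bound.

\begin{corollary}\label{cor:upper}
Let $F$ have $n\ge4$ variables and let $s=\CS(F)\ge2$. Then
$$\TCS(F)\le(\log n)^{O(s)}\qquad\text{and}\qquad\TCS(F)\le2^{O(\sqrt{\log n\,\log s})}.$$
For fixed $s$, the first bound is $O((\log n)^{2s+1})$.
\end{corollary}

\begin{proof}
For the first bound take $h=\lceil\log n\rceil$ in Theorem~\ref{thm:upper}, and use $\binom{h+s}{s}\le(h+1)^s$. For the second take $h=\lceil\sqrt{\log n/\log s}\,\rceil$, and use $\binom{h+s}{s}\le(s+1)^h$ and $s\le n+2$.
\end{proof}

For a single-sink DAG $G$, the formula $\Peb_G[\vee]$ has two variables $v_1,v_2$ for each vertex $v$. It states that $v_1\vee v_2$ holds whenever the corresponding disjunction holds at all predecessors of $v$, and that it fails at the sink. Lower bounds on its general clause space were known for special graphs, such as trees and pyramids \cite{NH08}. Jaser and Tor\'an proved that $\TCS(\Peb_G[\vee])=\Theta(\Blue(G))$ \cite[Section~5]{JT26}. Inserting this in Corollary~\ref{cor:upper} gives a bound for all graphs.

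\begin{corollary}
For every single-sink DAG $G$ with $n\ge4$ vertices,
$$\CS(\Peb_G[\vee])=\Omega\Bigl(\frac{\log\Blue(G)}{\log\log n}\Bigr)
\qquad\text{and}\qquad
\log\CS(\Peb_G[\vee])=\Omega\Bigl(\frac{\log^2\Blue(G)}{\log n}\Bigr).$$
In particular, $\Blue(G)\ge n^{\varepsilon}$ implies $\CS(\Peb_G[\vee])\ge n^{\Omega(\varepsilon^2)}$.
\end{corollary}

\section{Conclusions and open problems}

The blue and black minima in~(\ref{eq:char}) can differ superpolynomially. For clause space up to $\sqrt{\log n}$ we have determined the largest gap, except for the constant in the exponent. Theorem~\ref{thm:vspace} shows that such a gap requires many variables in memory.

For larger space our bounds do not match. With polylogarithmic clause space, the largest tree-like space lies between $2^{\Omega(\sqrt{\log n})}$ and $2^{O(\sqrt{\log n\log\log n})}$. We do not know whether $\TCS(F)\le\CS(F)^{O(1)}\,2^{O(\sqrt{\log n})}$ holds for all formulas. Our small space refutations are very long, so they also leave open whether $\Blue(G)/\Black(G)$ can grow faster than the logarithm of the number of vertices of $G$. Finally, it would be interesting to extend Theorem~\ref{thm:upper} to monomial space in Polynomial Calculus.

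\begin{thebibliography}{JMNZ12}
\small

\bibitem[AD08]{AD08}
A.~Atserias and V.~Dalmau. A combinatorial characterization of resolution width. \emph{J. Comput. Syst. Sci.} 74(3), 2008.

\bibitem[Bar89]{Bar89}
D.~A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in $\mathrm{NC}^1$. \emph{J. Comput. Syst. Sci.} 38(1), 1989.

\bibitem[BBI16]{BBI16}
P.~Beame, C.~Beck and R.~Impagliazzo. Time-space trade-offs in resolution: superpolynomial lower bounds for superlinear space. \emph{SIAM J. Comput.} 45(4), 2016.

\bibitem[BIW04]{BIW04}
E.~Ben-Sasson, R.~Impagliazzo and A.~Wigderson. Near optimal separation of tree-like and general resolution. \emph{Combinatorica} 24(4), 2004.

\bibitem[BN11]{BN11}
E.~Ben-Sasson and J.~Nordstr\"om. Understanding space in proof complexity: separations and trade-offs via substitutions. \emph{ICS}, 2011. arXiv:1008.1789.

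\bibitem[BW01]{BW01}
E.~Ben-Sasson and A.~Wigderson. Short proofs are narrow---resolution made simple. \emph{J. ACM} 48(2), 2001.

\bibitem[CEI96]{CEI96}
M.~Clegg, J.~Edmonds and R.~Impagliazzo. Using the Groebner basis algorithm to find proofs of unsatisfiability. \emph{STOC}, 1996.

\bibitem[CLNV15]{CLNV15}
S.~M. Chan, M.~Lauria, J.~Nordstr\"om and M.~Vinyals. Hardness of approximation in PSPACE and separation results for pebble games. \emph{FOCS}, 2015. arXiv:2305.19104.

\bibitem[CS82]{CS82}
D.~A. Carlson and J.~E. Savage. Extreme time-space tradeoffs for graphs with small space requirements. \emph{Inf. Process. Lett.} 14(5), 1982.

\bibitem[ET01]{ET01}
J.~L. Esteban and J.~Tor\'an. Space bounds for resolution. \emph{Inf. Comput.} 171(1), 2001.

\bibitem[ET03]{ET03}
J.~L. Esteban and J.~Tor\'an. A combinatorial characterization of treelike resolution space. \emph{Inf. Process. Lett.} 87(6), 2003.

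\bibitem[GKT19]{GKT19}
N.~Galesi, L.~Ko{\l}odziejczyk and N.~Thapen. Polynomial calculus space and resolution width. \emph{FOCS}, 2019.

\bibitem[JMNZ12]{JMNZ12}
M.~J\"arvisalo, A.~Matsliah, J.~Nordstr\"om and S.~\v{Z}ivn\'y. Relating proof complexity measures and practical hardness of SAT. \emph{CP}, 2012.

\bibitem[JT26]{JT26}
L.-M. Jaser and J.~Tor\'an. The blue pebbling cost and the space in tree-like and negative Resolution. arXiv:2608.06443, 2026.

\bibitem[NH08]{NH08}
J.~Nordstr\"om and J.~H{\aa}stad. Towards an optimal separation of space and length in resolution. \emph{STOC}, 2008. arXiv:0803.0661.

\bibitem[Nor13]{Nor13}
J.~Nordstr\"om. Pebble games, proof complexity, and time-space trade-offs. \emph{Log. Methods Comput. Sci.} 9(3), 2013.

\bibitem[Par19]{Par19}
P.~Parys. Parity games: Zielonka's algorithm in quasi-polynomial time. \emph{MFCS}, 2019.

\bibitem[PI00]{PI00}
P.~Pudl\'ak and R.~Impagliazzo. A lower bound for DLL algorithms for $k$-SAT. \emph{SODA}, 2000.

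\bibitem[PR23]{PR23}
T.~Papamakarios and A.~Razborov. Space characterizations of complexity measures and size-space trade-offs in propositional proof systems. \emph{J. Comput. Syst. Sci.} 137, 2023. ECCC TR21-074.

\bibitem[Raz18]{Raz18}
A.~Razborov. On space and depth in resolution. \emph{Comput. Complexity} 27(3), 2018. ECCC TR16-184.

\bibitem[TW21]{TW21}
J.~Tor\'an and F.~W\"orz. Reversible pebble games and the relation between tree-like and general resolution space. \emph{Comput. Complexity} 30, 2021.

\bibitem[Urq11]{Urq11}
A.~Urquhart. The depth of resolution proofs. \emph{Studia Logica} 99, 2011.

\end{thebibliography}
\end{document}
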